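\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\newenvironment{pf}{\begin{trivlist}\item[\hskip\labelsep Proof:]}{\qed\end{trivlist}}
\renewcommand{\labelenumi}{(\alph{enumi})}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\PU}{\operatorname{PU}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Stab}{\operatorname{Stab}}
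\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[The Fibonacci Representation in Genus Two]{The Kernel and Image of the Fibonacci Representation in Genus Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It has been asked whether the kernel of the $\mathrm{SO}(3)$ quantum representation of the mapping class group of a closed surface at a prime level $p$ is generated by the $p$th powers of Dehn twists, and whether its image is arithmetic. We show that in genus two at level five both answers are no. The image is not finitely presented, so the kernel is not the normal closure of any finite set. Nor is it generated by its periodic and reducible elements. The commutator subgroup of the image has index five and is normal in an arithmetic lattice of $\PU(4,1)$, with a cocompact Fuchsian group as quotient.
\end{abstract}

\maketitle

\tableofcontents

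\section*{Introduction}

The three-manifold invariants which Reshetikhin and Turaev \cite{RT} built from quantum groups at roots of unity come with finite-dimensional projective representations of mapping class groups. The best known are those attached to $\mathrm{SO}(3)$, a genus $g\geq 2$ and a prime level $p\geq5$ \cite{BHMV}. Their images are infinite \cite{Funar99}, are dense in a projective unitary group \cite{FLW,LW}, and preserve a lattice over a ring of cyclotomic integers \cite{GM}. These results identify neither the kernel nor the image.

There is a natural candidate for each. The $p$th powers of Dehn twists act trivially, and Masbaum and Andersen asked whether they generate the kernel (see \cite[Section 1.2]{FP}). This is the Injectivity Question of Funar's survey \cite[Section 2.1]{Funar20}, posed there for all $g\geq2$ and all primes $p\geq5$. In genus two the hyperelliptic involution acts trivially because it is central, so the real question is whether any further relation is needed. The image lies in an arithmetic group, and the Arithmeticity Question of the same survey asks whether it has finite index. Funar and Pitsch \cite{FP} showed that in many cases the two answers cannot both be yes.

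The cases decided in the literature concern small surfaces with marked points, and they favor the expected kernel. Two-dimensional representations are treated in \cite{AMU,FK}. The strongest results are those of Deroin and March\'e \cite{DM} on the level five, or \emph{Fibonacci,} representations. When the genus and the number of marked points are $(0,4)$, $(0,5)$, $(1,2)$, $(1,3)$ or $(2,1)$, they show that the representation is the holonomy of a complex hyperbolic structure on a compactified moduli space. The fundamental group of that space is the mapping class group modulo fifth powers of twists, so the kernel is the expected one and the image is a lattice. No closed surface is on this list. For the closed surface of genus two the moduli space has dimension three, while the representation acts on a ball of dimension four.

This article settles both questions for that surface at level five. Let $\Gamma$ be the image and $\Lambda\subset\PU(4,1)$ the arithmetic lattice containing it. Theorem~\ref{th:image} says that $[\Gamma,\Gamma]$ has index five in $\Gamma$ and is normal in $\Lambda$, and that the quotient of $\Lambda$ by it is a cocompact Fuchsian group. Thus $\Gamma$ has infinite index. Theorem~\ref{th:kernel} says that $\Gamma$ is not finitely presented. So the proposed description of the kernel is false, and no finite list of further relations repairs it. The argument is special to this genus and level, and we make no claim about the others.

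Section 1 writes down the representation and an invariant unimodular lattice. That the representation is a specialization of the one found by Jones \cite{Jones} is due to Funar \cite{Funar20}, and unimodular lattices in genus two were constructed by Gilmer, Masbaum and van Wamelen \cite{GMW}. We rederive both facts in the form we need.

Section 2 concerns the ball quotient alone. Siegel's formula shows that the divisor cut out by the vectors of norm one has numerically trivial normal bundle.

Section 3 maps a finite cover of the moduli space of stable curves to the ball quotient. Such covers are studied in \cite{AF,EF}, and the use of the Toledo class and Siu's theorem to obtain a holomorphic map follows \cite{DM}. We show that the image is a normal hypersurface disjoint from the divisor of Section 2.

Section 4 shows that $\Gamma$ is the full stabilizer of a lift of this hypersurface. The proof uses the singularity obtained by contracting the separating boundary divisor, which was noticed in \cite{DM}.

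Section 5 puts the two divisors into a fibration, by an argument familiar from Totaro \cite{Totaro}, and shows that its base is hyperbolic. Fibrations of ball quotients over curves were found in dimension two by Livn\'e \cite{Livne} and in dimension three by Deraux \cite{Deraux}.

Finally, Section 6 deduces the results on the kernel. The failure of finite presentation parallels a theorem of Kapovich \cite{Kapovich} on fibered complex hyperbolic surfaces.

\section{The Representation and Its Lattice}\label{sec:rep}

Let $\Sigma$ be a closed oriented surface of genus two and $\Mod$ its mapping class group. Write $t_c$ for the Dehn twist about a curve $c$. The twists $t_1,\dots,t_5$ about a chain of nonseparating curves $c_1,\dots,c_5$ generate $\Mod$. They are conjugate, and they satisfy the braid relations and $(t_1\cdots t_5)^6=1$.

Let $\zeta=e^{\pm2\pi i/5}$. The sign is immaterial until Section~\ref{sec:period}, where it will be fixed. Put
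$$E=\QQ(\zeta),\qquad k=\QQ(\sqrt5),\qquad \OO=\ZZ[\zeta],\qquad \varpi=1-\zeta.$$
Then $\OO/\varpi=\FF_5$, and the elements of $\OO$ of absolute value one form the group $\mu_{10}$ of tenth roots of unity.

We use the following facts from \cite{BHMV} about the Fibonacci representation $\rho\colon\Mod\to\operatorname{PGL}(V)$. Each pants decomposition gives a basis of $V$, indexed by the colorings of its curves by $0$ and $2$ in which no pair of pants has exactly one boundary circle colored $2$. The twist about a curve of the decomposition is diagonal in this basis. Suitably scaled, it acts by $1$ where the curve has color $2$ and by a fixed primitive fifth root of unity where it has color $0$. The four choices of this root give Galois conjugate representations, which have the same kernel, and we take it to be $\zeta$. We denote the scaled operator by $t_c$ also.

Counting colorings, $\dim V=5$, and the eigenvalues $1,\zeta$ of $t_c$ have multiplicities $3,2$ if $c$ is nonseparating and $1,4$ if $c$ is separating. Put $\Gamma=\rho(\Mod)$. It is generated by conjugate elements of order five, so its abelianization has order dividing five.

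Call a Hermitian $\OO$-lattice of rank $m$ \emph{admissible} if it is unimodular, has signature $(m-1,1)$ at the given real place of $k$, is positive definite at the other, and has nonsquare determinant modulo $\varpi$.

\begin{proposition}\label{pr:lattice}
The representation $\rho$ is irreducible, and $V=L\otimes_\OO\CC$ for an admissible lattice $(L,h)$ preserved by the $t_i$.
\end{proposition}

\begin{pf}
The scaling of $t_c$ is determined by its eigenvalues and their multiplicities, so it is compatible with conjugation. Hence the operators $t_i$ satisfy the braid relations exactly. Since $(t_i-1)(t_i-\zeta)=0$, the space $V$ is a module over the Hecke algebra of $S_6$ with parameter $-\zeta$. This parameter has order $10>6$, so the algebra is semisimple. Its simple modules have the same dimensions, eigenvalue multiplicities and branching rules as those of $S_6$ \cite{Wenzl}.

The group $\Gamma$ is not abelian, for otherwise a separating twist would act as a power of $t_1$, which the multiplicities forbid. As $S_6$ has no simple module of dimension $2$, $3$ or $4$, the module $V$ is simple. A transposition has traces $3,1,-1,-3$ on the four simple modules of dimension five. So $V$ is the only five-dimensional module on which the $t_i$ do not all commute and have multiplicities $3,2$.

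We now exhibit such a module. Put $d=|\varpi|$ and $\eta=\varpi/d$, so that $d^2=(5-\sqrt5)/2$ and $\eta^2=-\zeta$. The Temperley--Lieb generators $e_1,\dots,e_5$ with loop value $d$ act with rank two on the span of the noncrossing matchings
\begin{gather*}
a_1=(12)(34)(56),\qquad a_2=(16)(23)(45),\\
b_1=(12)(36)(45),\qquad b_2=(16)(25)(34),\qquad b_3=(14)(23)(56).
\end{gather*}
They are self-adjoint for the Hermitian form $h$ whose value on two matchings is $d^{\,n-1}$, where $n$ is the number of loops in their union. Since $1-\eta d+\eta^2=0$, the operators $1-\eta e_i$ satisfy the braid relations. They are unitary with eigenvalues $1,1,1,\zeta,\zeta$ and do not all commute, so we may identify them with the $t_i$.

Each $e_i$ sends a matching either to $d$ times itself or to a matching named by the other letter. Hence the $t_i$ preserve the $\OO$-span $L$ of $a_1,a_2,\eta b_1,\eta b_2,\eta b_3$. Its Gram matrix is
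$$\begin{pmatrix}
d^2&1&\bar\varpi&\bar\varpi&\bar\varpi\\
1&d^2&\bar\varpi&\bar\varpi&\bar\varpi\\
\varpi&\varpi&d^2&1&1\\
\varpi&\varpi&1&d^2&1\\
\varpi&\varpi&1&1&d^2
\end{pmatrix}.$$
This has the eigenvalue $d^2-1$ three times. The other two eigenvalues have positive sum and product $(d^2-1)(d^2-2)$. At the two real places $d^2$ is $(5\mp\sqrt5)/2$, which gives the signatures. The determinant $(d^2-1)^4(d^2-2)$ is a unit, and is congruent to the nonsquare $3$ modulo $\varpi$.
\end{pf}

Let $\BB$ be the complex four-ball of negative lines in $V$, and let $\Lambda=\mathrm U(L)/\mu_{10}$. Since $h$ is definite at one place, $\Lambda$ is a cocompact arithmetic lattice in $\PU(4,1)$. It contains $\Gamma$. The tangent space to $\BB$ at a line $\ell$ is $\Hom(\ell,\ell^\perp)$.

\begin{lemma}\label{lm:twists}\hspace{1in}
\begin{enumerate}
\item The fixed set of a nonseparating twist in $\BB$ is a two-ball. At each of its points the twist has eigenvalues $1,1,\zeta,\zeta$ on the tangent space to $\BB$.
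\item The plane $U$ of vectors fixed by $t_1$ and $t_3$ has signature $(1,1)$.
\item The twist about the separating curve $c$ which surrounds $c_1\cup c_2$ has a unique fixed point $o\in\BB$, and $\Stab_\Lambda(o)\subset\Gamma$.
\end{enumerate}
\end{lemma}

\begin{pf}
The Gram matrix of $a_1,b_1,b_2$ has leading minors $d^2$, $d^2(d^2-1)$ and $d^2(d^2-1)^2$, so it is positive definite. The first two of these vectors span the $\zeta$-eigenspace of $t_1$, and all three span $U^\perp$. This proves (a) and (b).

By the branching rule for $S_3\times S_3\subset S_6$ we have $V=o\oplus(W\otimes W)$. Here $o$ is a line, $W$ is the simple two-dimensional Hecke module, $t_1,t_2$ act on the first factor, and $t_5,t_4$ act in the same way on the second. The two summands must be the eigenspaces of $t_c$.

The projective action of $\langle t_1,t_2\rangle$ on $W$ is a nontrivial quotient of the triangle group of type $(2,3,5)$, which is the simple group $A_5$. So the commutator subgroup of the linear action is the binary icosahedral group $I$. Since $W\otimes W$ is irreducible under the finite group $I\times I$, it is definite, and by the signature it is positive. Thus $o$ is negative and is the only fixed point of $t_c$ in $\BB$.

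The group $A=\Stab_\Lambda(o)$ is finite and acts faithfully on the tangent space at $o$, which we identify with $W\otimes W$. This action is defined over $E$, so the scalars in $A$ lie in $\mu_{10}$. The subgroup $A\cap\Gamma$ contains $I\otimes I$, of order $7200$. It contains $-1$ and $t_c=\zeta$, and so contains $\mu_{10}$. The half twist $t_1(t_2t_1)\cdots(t_5\cdots t_1)$ is an involution in $\Mod$ which preserves $c$ and conjugates $t_i$ to $t_{6-i}$. By Schur's Lemma it acts as $\pm s$, where $s$ exchanges the two factors. Hence $s\in A\cap\Gamma$.

Now $s$ is a reflection. The group generated by its conjugates under $I\otimes I$ contains every $g\otimes g^{-1}$, and these normally generate $I\otimes I$. So this group is $A_0=\langle I\otimes I,s\rangle$, of order $14400$. Let $A_1\supset A_0$ be the group generated by all complex reflections in $A$. By Shephard and Todd \cite{ST}, an irreducible reflection group of rank four is either monomial, and so solvable, or has order $120$, $1152$, $7680$, $14400$, $46080$ or $155520$. Only $14400$ is divisible by $25$. Therefore $A_1=A_0$, and this is the Coxeter group $H_4$.

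A linear map normalizing $H_4$ can be rescaled to be real orthogonal. It then permutes the chambers, and since the Coxeter diagram has no symmetry it lies in $H_4$. As $A$ normalizes $A_1$, we get $A=\mu_{10}A_0\subset\Gamma$.
\end{pf}

A \emph{unit vector} is an $x\in L$ with $h(x,x)=1$. For such a vector $L=\OO x\oplus x^\perp$, and $x^\perp$ is again admissible. The \emph{mirror} $\BB_x$ is the set of negative lines orthogonal to $x$. It is the fixed set of the reflection $r_x\in\Lambda$, of order ten, which multiplies $x$ by $-\zeta$ and fixes $x^\perp$.

\begin{lemma}\label{lm:sign}
There is a homomorphism $\epsilon\colon\Lambda\to\{\pm1\}$, depending only on the reduction modulo $\varpi$, such that $\epsilon(\Gamma)=1$ and $\epsilon(r_x)=-1$ for every unit vector $x$.
\end{lemma}

\begin{pf}
An element $g$ of $\mathrm U(L)$ induces an isometry $\bar g$ of the five-dimensional quadratic space $L/\varpi L$. Let $\epsilon(g)$ be the spinor norm of $\det(\bar g)\bar g$, which lies in $\FF_5^\times/(\FF_5^\times)^2=\{\pm1\}$. Scalars reduce to $\pm1$, so $\epsilon$ is defined on $\Lambda$. It kills $\Gamma$, which is generated by elements of order five. For $g=r_x$, the map $\det(\bar g)\bar g$ fixes $x$ and is $-1$ on $x^\perp$. Its spinor norm is the determinant of $x^\perp$, a nonsquare.
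\end{pf}

\section{The Mirror Divisor}

Let $\Lambda'$ be any normal subgroup of finite index in $\Lambda$ whose elements are represented by matrices congruent to $1$ modulo $15$. These matrices form a torsion-free subgroup of $\SU(L)$, which we identify with $\Lambda'$. Notice that $\epsilon(\Lambda')=1$. The quotient $Y=\Lambda'\backslash\BB$ is a smooth projective fourfold on which $\Lambda$ acts. The tautological line bundle gives an ample class $H$ on $Y$, and $K_Y=5H$.

We write $\equiv$ for numerical equivalence. We will often use the Hodge Index Theorem: on a smooth projective $n$-fold with ample class $H$, the pairing $D\cdot D'\cdot H^{n-2}$ on numerical classes of divisors is nondegenerate with exactly one positive direction. In particular, a class orthogonal to a nonzero class of square zero has nonpositive square, and has square zero only if the two are proportional.

Suppose two distinct mirrors $\BB_x$ and $\BB_y$ meet. Then $x$ and $y$ span a plane which is positive definite at both places. So the algebraic integer $h(x,y)$ has absolute value less than one in every embedding, and is zero. Thus mirrors meet only at right angles. Since $h(gx,x)$ is congruent to $1$ modulo $15$ for $g\in\Lambda'$, distinct $\Lambda'$-translates of a mirror are disjoint.

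It follows that the mirrors project to a reduced $\Lambda$-invariant divisor $M\subset Y$, the \emph{mirror divisor,} whose components are smooth and meet transversally. The same construction applies to any admissible lattice and any subgroup of finite index in its congruence subgroup of level $15$. The component $D$ of $M$ covered by $\BB_x$ is such a quotient for the lattice $x^\perp$. Its normal bundle has fibers $\Hom(\ell,\CC x)$, and so has class $-H$. The other components cut out its own mirror divisor $M_D$. Therefore
\begin{equation}\label{eq:restrict}
D|_D\equiv-H,\qquad M|_D\equiv M_D-H.
\end{equation}

\begin{lemma}\label{lm:siegel}
For an admissible lattice of rank $m=3,4,5$ the mirror divisor satisfies $M\cdot H^{m-2}=\kappa_m H^{m-1}$, where $\kappa_3=2$, $\kappa_4=1$ and $\kappa_5>0$.
\end{lemma}

\begin{pf}
In this proof $L$ denotes the given lattice. Let $\mathbf G$ be its special unitary group over $k$ and $\mathbf G_x$ the stabilizer of a unit vector $x$. A subscript $\infty$ denotes points over $k\otimes\RR$. Give $L\otimes\RR$ and $k\otimes\RR$ the Lebesgue measures for which $L$ and $\OO_k$ have covolume one. Their quotient is a measure $\nu$ on the real quadric $h(x,x)=1$. Choose Haar measures on $\mathbf G_\infty$ and $\mathbf G_{x,\infty}$ whose quotient is $\nu$. Siegel's formula says that for $\Phi$ of finite index in $\SU(L)$,
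\begin{equation}\label{eq:siegel}
\sum_{x}\frac{\vol(\Phi_x\backslash\mathbf G_{x,\infty})}{\vol(\Phi\backslash\mathbf G_\infty)}=\prod_{\mathfrak p}\alpha_{\mathfrak p}.
\end{equation}
The sum is over the $\Phi$-orbits of unit vectors, and $\alpha_{\mathfrak p}$ is the density of solutions of $h(x,x)=1$ at the prime $\mathfrak p$ of $k$.

Let us recall why this holds. The left side does not depend on $\Phi$, so take $\Phi=\SU(L)$. The quadric has a rational point by Hasse--Minkowski. Witt's Theorem and strong approximation for $\mathbf G$ and $\mathbf G_x$ identify the orbits of unit vectors with the corresponding orbits over the finite adeles. Both groups have Tamagawa number one \cite{Weil}, so each summand is the measure of the corresponding adelic orbit.

\emph{The real places.} Normalize the Haar measures instead by taking the top power of the invariant form representing $H$ on the ball, and mass one on a maximal compact subgroup. For $\Phi$ of level $15$ each component of $M$ comes from ten orbits of unit vectors. So with these measures the left side of (\ref{eq:siegel}) is $10\,M\cdot H^{m-2}/H^{m-1}$.

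In orthonormal coordinates at a real place, ordinary Lebesgue measures on $\CC^m$ and $\RR$ induce a measure $\nu_0$ on the quadric. At the definite place it has mass $v_m=\pi^m/(m-1)!$, so the quotient of the new Haar measures is $\nu_0/v_m$. The same is true at the indefinite place. Indeed, all three measures are given by invariant forms, which may be compared after passing to the compact dual. There the balls become projective spaces of volume one, and we are back in the definite case. Finally, for ordinary Lebesgue measure the unimodular lattice $L$ has covolume $(\sqrt{125}/4)^m$ and $\OO_k$ has covolume $\sqrt5$. Thus
\begin{equation}\label{eq:kappa}
10\,\kappa_m=v_m^2\,\sqrt5\left(\frac4{\sqrt{125}}\right)^{m}\prod_{\mathfrak p}\alpha_{\mathfrak p}
=\frac{(2\pi)^{2m}\,5^{(1-3m)/2}}{(m-1)!^2}\prod_{\mathfrak p}\alpha_{\mathfrak p}.
\end{equation}

\emph{The finite places.} The quadric is smooth modulo every $\mathfrak p$, so the densities are found by counting points modulo $\mathfrak p$. Let $\chi$ be the quadratic character of $E/k$. For $\mathfrak p\nmid5$ the count gives $\alpha_{\mathfrak p}=1-\chi(\mathfrak p)^mN\mathfrak p^{-m}$.

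For $\mathfrak p=(\sqrt5)$ the residue of $h(x,x)$ depends only on $x$ modulo $\varpi$. So $\alpha_{\mathfrak p}=n_m/5^{m-1}$, where $n_m$ is the number of vectors of norm one in an $m$-dimensional quadratic space over $\FF_5$ of nonsquare determinant. Here $n_3=25-5=20$, $n_4=125+5=130$ and $n_5>0$. In particular $\kappa_5>0$.

The Bernoulli numbers of the characters modulo $5$ give $L(-2,\chi)=4/5$ and $\zeta_k(-3)=1/60$. By the functional equations,
$$L(3,\chi)=\frac{16\pi^6}{5^6},\qquad \zeta_k(4)=\frac{4\pi^8}{16875\sqrt5}.$$
Substituting in (\ref{eq:kappa}),
\begin{align*}
10\,\kappa_3&=\frac{(2\pi)^6}{4\cdot5^4}\cdot\frac{20}{25}\cdot\frac1{L(3,\chi)}=20,\\
10\,\kappa_4&=\frac{(2\pi)^8}{36\cdot5^{11/2}}\cdot\frac{130}{125}\cdot\frac{625}{624}\cdot\frac1{\zeta_k(4)}=10.
\end{align*}
\end{pf}

\begin{proposition}\label{pr:mirror}
The divisor $M\subset Y$ is nonzero, and its restriction to each of its components is numerically trivial.
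\end{proposition}

\begin{pf}
It is nonzero because $\kappa_5>0$. Let $D$ be a component, and compute intersection numbers on the threefold $D$. Since $\kappa_4=1$ we have $M_D\cdot H^2=H^3$. Let $S$ run over the components of $M_D$. By (\ref{eq:restrict}) in one dimension lower, and since $\kappa_3=2$,
$$M_D^2\cdot H=\sum_S(M_S-H|_S)\cdot H|_S=\sum_S(H|_S)^2=M_D\cdot H^2=H^3.$$
Hence $(M_D-H)\cdot H^2=0$ and $(M_D-H)^2\cdot H=0$. By the Hodge Index Theorem $M_D-H\equiv0$, and (\ref{eq:restrict}) finishes the proof.
\end{pf}

\section{The Period Map}\label{sec:period}

Let $\lambda,\delta_0,\delta_1$ be the Hodge class and the boundary classes on the stack $\Mbar_2$ of stable curves. We need the following standard facts (see \cite{ACG} in general).
\begin{itemize}
\item The Picard group is freely generated by $\lambda$ and $\delta_1$, and $10\lambda=\delta_0+2\delta_1$ \cite{Cornalba}.
\item $H^1(\Mbar_2,\QQ)=0$ and $H^2(\Mbar_2,\QQ)=\QQ\lambda\oplus\QQ\delta_1$ \cite{AC}.
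\item The canonical class is $13\lambda-2\delta_0-2\delta_1$ \cite{HM}.
\item The class $s\lambda-\delta_0-\delta_1$ is ample for $s>11$ \cite{CH}.
\item On a pencil of elliptic tails, $\lambda$ has degree $1$ and $\delta_1$ has degree $-1$.
\end{itemize}
Put $\xi=\lambda+\delta_1=11\lambda-\delta_0-\delta_1$. Then $\xi$ is nef, and $2\xi$ is the sum of $\delta_1$ and the ample class $12\lambda-\delta_0-\delta_1$. So $\xi^3>0$, and $\xi$ is positive on every curve not contained in the separating boundary divisor.

Let $\Mod'$ consist of the elements of $\rho^{-1}(\Lambda')$ which act trivially on $H_1(\Sigma,\ZZ/5)$. It is normal, and the quotient $G=\Mod/\Mod'$ is finite. It contains the subgroup $\Mod[5]$ generated by fifth powers of twists. Let $X$ be the normalization of $\Mbar_2$ in the cover of $\mathcal M_2$ defined by $\Mod'$.

\begin{lemma}
The variety $X$ is smooth and projective. Local coordinates on it are obtained from those on $\Mbar_2$ by taking fifth roots of the parameters which smooth the nodes.
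\end{lemma}

\begin{pf}
Near a stable curve with $r$ nodes, the local fundamental group of $\mathcal M_2$ is a finite extension of the group $\ZZ^r$ of multitwists about the vanishing cycles. We must show that it meets $\Mod'$ in $(5\ZZ)^r$. By Serre's Lemma an element of it acting trivially on homology modulo $5$ is a multitwist. The nonseparating vanishing cycles have classes among $u,v,u+v$, with $u$ and $v$ independent. The symmetric squares of these classes are independent modulo $5$, so the corresponding exponents are divisible by five. There is at most one separating vanishing cycle. Its twist has order five under $\rho$ and $\Lambda'$ is torsion-free, so its exponent is divisible by five too.
\end{pf}

We use the same names for classes on $\Mbar_2$ and for their pullbacks to $X$. If $\Delta_0,\Delta_1$ are the reduced boundary divisors of $X$, then $\delta_i=5\Delta_i$ and
\begin{equation}\label{eq:canonical}
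K_X=13\lambda-\tfrac65(\delta_0+\delta_1)=\lambda+\tfrac65\delta_1.
\end{equation}
The components of $\Delta_1$ are smooth and disjoint. No element of $\Mod'$ exchanges the two sides of a separating curve, so each of these components maps onto $\Mbar_{1,1}\times\Mbar_{1,1}$. The $G$-invariant rational cohomology of $X$ is that of $\Mbar_2$.

By van Kampen's Theorem $\pi_1(X)=\Mod'/\Mod[5]$, and $\Mod$ acts on the universal cover $\widetilde X$, lifting the action of $G$. Each boundary component of $\widetilde X$ is fixed pointwise by a Dehn twist, which multiplies the normal coordinate by a primitive fifth root of unity.

\begin{proposition}\label{pr:period}
For one of the two choices of $\zeta$ there is a $\rho$-equivariant holomorphic map $\tilde f\colon\widetilde X\to\BB$. The induced map $f\colon X\to Y$ satisfies $f^*H=a\xi$, where $a$ is a positive integer multiple of $1/10$. It contracts the components of $\Delta_1$ to points, and contracts no curve not contained in $\Delta_1$. The preimage of $\Delta_1$ in $\widetilde X$ is mapped onto the orbit $\Gamma o$.
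\end{proposition}

\begin{pf}
By Eells and Sampson \cite{ES} there is a harmonic map $f\colon X\to Y$ inducing $\rho\colon\pi_1(X)\to\Lambda'$. It commutes with $G$ up to homotopy, so $f^*H$ is $G$-invariant. The fundamental group of a component of $\Delta_1$ maps into the stabilizer of a point of $\Gamma o$, and so has trivial image in $\Lambda'$. Hence $f^*H$ vanishes on pencils of elliptic tails, and $f^*H=a\xi$ for some $a\in\QQ$.

Let $Z$ be the normalization of the closed one-dimensional stratum of $X$ obtained by pinching $c_1$ and $c_3$. An element of $\Mod'$ preserving $c_1\cup c_3$ preserves each curve with its orientation. So $Z$ covers $\Mbar_{0,4}$, say with degree $n$, and is ramified exactly over the three boundary points, with index five. On $\Mbar_{0,4}$ the class $\lambda$ vanishes. Exactly one of the three boundary points is separating, so $\delta_1$ has degree one. Thus $f^*H\cdot Z=an$.

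We can also compute this degree from the monodromy. The group $\pi_1(Z)$ preserves the disc of negative lines in the plane $U$ of Lemma~\ref{lm:twists}(b), and on this disc $2H$ is the class of the cotangent bundle. Since $t_1$ and $t_3$ act trivially on $U$, the action on the disc extends to the fundamental group of the orbifold $\Mbar_{0,4}$ with three points of order five. The three standard generators are twists about curves which complete $c_1,c_3$ to a pants decomposition. Each color of such a curve occurs once in $U$, so each generator rotates the disc through $\pm2\pi/5$.

Pull the cotangent bundle of the disc back to the orbifold by a smooth equivariant map. The resulting orbifold line bundle has degree $2a$. Modulo $\ZZ$ its degree is the sum of its local rotation numbers, so
$$2a\in\frac{\pm1\pm1\pm1}5+\ZZ.$$
Thus $a$ is a nonzero multiple of $1/10$.

Now $(f^*H)^3=a^3\xi^3\neq0$, so $f$ has real rank six somewhere. Siu's Theorem \cite{Siu} says that a harmonic map from a compact K\"ahler manifold to a compact ball quotient which has real rank at least four somewhere is holomorphic or antiholomorphic. Replacing $\zeta$ by $\bar\zeta$ conjugates the complex structure of $\BB$, so we may take $f$ holomorphic. Then $a>0$.

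Let $\tilde f$ be the $\Mod'$-equivariant lift of $f$. For $g\in\Mod$ the map $\rho(g)^{-1}\tilde f g$ is also holomorphic and $\Mod'$-equivariant. In negative curvature, an equivariant harmonic map whose image does not lie in a geodesic is unique \cite{Hartman}. So $\tilde f$ is equivariant for all of $\Mod$. A boundary component fixed by a separating twist is therefore sent to the unique fixed point of that twist. Finally, $\xi$ is positive on every curve not in $\Delta_1$, so no such curve is contracted.
\end{pf}

Define the \emph{weight} $w(D)$ of a $G$-invariant divisor class $D$ on $X$ to be its coefficient of $\lambda$ in the basis $\lambda,\delta_1$. Since $\Delta_1$ is contracted to points, $\delta_1\cdot\xi^2=0$, and so
\begin{equation}\label{eq:weight}
D\cdot\xi^2=w(D)\,\xi^3.
\end{equation}

\begin{lemma}\label{lm:weight}
A $G$-invariant effective divisor on $X$ either is supported on $\Delta_1$ and has weight zero, or has weight at least one.
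\end{lemma}

\begin{pf}
It suffices to consider the sum of one orbit of prime divisors. The divisor $\Delta_1$ has weight zero and $\Delta_0=\delta_0/5$ has weight two. The cover is \'etale over $\mathcal M_2$, so any other orbit is the pullback of a divisor on the stack $\Mbar_2$, and has integer weight. It is not contracted by $f$, so its weight is positive by (\ref{eq:weight}).
\end{pf}

Let $F=f(X)$, an irreducible $G$-invariant hypersurface in $Y$. Let $\widetilde F=\tilde f(\widetilde X)$. It is an irreducible component of the preimage of $F$ in $\BB$, and $\Gamma$ preserves it.

\begin{proposition}\label{pr:hypersurface}\hspace{1in}
\begin{enumerate}
\item $F$ is disjoint from $M$ and numerically proportional to it.
\item $F$ is normal, and on $X\setminus\Delta_1$ the map $f$ is a local isomorphism onto $F$ outside a set of codimension two.
\item A nonseparating twist fixes a smooth point of $\widetilde F$ at which it acts on the normal line by a primitive fifth root of unity.
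\end{enumerate}
\end{proposition}

\begin{pf}
The class $f^*M$ is $G$-invariant and vanishes on curves in $\Delta_1$, so it equals $b\xi$ for some $b$. Proposition~\ref{pr:mirror} gives $M^2\cdot H\cdot F=0$, so $b^2a\,\xi^3=0$ and $b=0$. Therefore $M\cdot F\cdot H^2=0$. Since $\rho$ is irreducible, $\widetilde F$ is not a mirror. So $F$ is not a component of $M$, and it is disjoint from $M$. Moreover $M^2\cdot H^2=0$, so the Hodge Index Theorem gives $F^2\cdot H^2\leq0$. By (\ref{eq:weight}),
\begin{equation}\label{eq:hodge}
w(f^*F)\leq0,
\end{equation}
with equality only if $F$ is numerically proportional to $M$.

We next describe the conormal line of $F$ in two ways. The third exterior power of $df$ is a section of $K_X\otimes f^*(K_Y^{-1}\otimes\Omega^1_Y)$. The differential of a reduced equation for $F$ gives a section of $f^*(\OO_Y(F)\otimes\Omega^1_Y)$. Let $R$ and $J$ be the divisorial parts of the zero schemes of these two sections. Both are effective and $G$-invariant. At a general point both sections span the conormal line, so they determine the same saturated line subsheaf of $f^*\Omega^1_Y$. Its class is
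$$K_X-5f^*H-R=f^*F-J.$$
Taking weights and using (\ref{eq:canonical}),
\begin{equation}\label{eq:adjunction}
1-5a-w(R)=w(f^*F)-w(J).
\end{equation}

The pullback of the metric of $Y$ induces a metric on the line bundle $K_X-R$ which is smooth outside a set of codimension two. By the Gauss equation, the Ricci curvature of a three-dimensional complex submanifold of $\BB$ is at most that of a totally geodesic one. So the Chern form of this metric is at least four times the form representing $f^*H$. The preimage of the intersection of two general hyperplane sections of $Y$ is a curve which avoids both $\Delta_1$ and the set of codimension two. Integrating over it gives
$$1-w(R)\geq4a.$$

As $a>0$ we have $w(R)<1$, so by Lemma~\ref{lm:weight} the divisor $R$ is supported on $\Delta_1$ and $w(R)=0$. Also $a\leq1/4$, and since $a$ is a multiple of $1/10$, in fact $a\leq1/5$. Thus the left side of (\ref{eq:adjunction}) is nonnegative. By (\ref{eq:hodge}) and Lemma~\ref{lm:weight} we conclude that
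$$a=1/5,\qquad w(f^*F)=0,\qquad w(J)=0.$$

The second equation completes (a). The third says that $J$ is supported on $\Delta_1$. A two-dimensional component of the singular locus of $F$ would be the image of a component of $J$, so there is none. A hypersurface which is smooth in codimension one is normal. Together with the statement about $R$ this gives (b).

For (c), take a general point of the boundary component of $\widetilde X$ fixed by the twist. There $\tilde f$ is a local isomorphism onto $\widetilde F$, and the twist has the eigenvalue $1$ twice on the tangent space. By Lemma~\ref{lm:twists}(a) its eigenvalue on the normal line is $\zeta$.
\end{pf}

\section{The Stabilizer of the Hypersurface}

Since $F$ is normal it is locally irreducible, so $\widetilde F$ is a connected component of the preimage of $F$ in $\BB$.

\begin{proposition}\label{pr:stabilizer}
The stabilizer of $\widetilde F$ in $\Lambda$ is $\Gamma$.
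\end{proposition}

\begin{pf}
Call a point of $\widetilde F$ \emph{mild} if the germ of $\widetilde F$ there is the image of a smooth germ under a finite map. We claim that the points which are not mild are exactly those of $\Gamma o$. Granting this, an element of $\Lambda$ preserving $\widetilde F$ sends $o$ into $\Gamma o$. It therefore lies in $\Gamma\cdot\Stab_\Lambda(o)$, which is $\Gamma$ by Lemma~\ref{lm:twists}(c).

A point outside $\Gamma o$ is the image of a point of $\widetilde X$ which is isolated in its fiber, so it is mild. It remains to show that $o$ is not.

Let $X\to X^c\to F$ be the Stein factorization of $f$. The first map contracts the components of $\Delta_1$ to normal points and is an isomorphism elsewhere. The second is finite, and is \'etale in codimension one by Proposition~\ref{pr:hypersurface}(b). Let $y\in F$ be the image of $o$. Let $S$ be a component of $\Delta_1$ lying over $y$, and let $x\in X^c$ be the point to which it is contracted. The link of $x$ is a circle bundle over $S$. Since $S$ maps onto a product of two curves, $b_2(S)\geq2$. By the Gysin sequence the link has nonzero second rational cohomology.

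Suppose there were a finite surjection $(\CC^3,0)\to(F,y)$. Form its fiber product with $(X^c,x)$ and normalize a three-dimensional component. The result is finite over $(\CC^3,0)$ and \'etale in codimension one, so by purity of the branch locus it is $(\CC^3,0)$ itself. We obtain a finite surjection $(\CC^3,0)\to(X^c,x)$.

On punctured neighborhoods this is a proper map of oriented manifolds of positive degree, so it is injective on rational cohomology. Passing to the limit over neighborhoods, the second cohomology of the link of $x$ injects into that of the five-sphere. This is a contradiction.
\end{pf}

\section{The Fibration and the Image}

\begin{proposition}\label{pr:fibration}
There is a surjective holomorphic map $p\colon Y\to C$ with connected fibers onto a smooth curve, equivariant for an action of $\Lambda$ on $C$. The hypersurface $F$ is the support of a fiber, and so is each connected component of $M$.
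\end{proposition}

\begin{pf}
By Proposition~\ref{pr:hypersurface}(a) there are positive integers $i,j$ such that $iF-jM$ defines a point of $\Pic^0(Y)$. This point is fixed by $G$. Suppose first that $\Pic^0(Y)^G$ is finite. Then after enlarging $i$ and $j$ the disjoint divisors $iF$ and $jM$ are linearly equivalent, and they define a morphism to $\mathbb P^1$.

Otherwise $Y$ carries a nonzero $G$-invariant holomorphic one-form. Its pullback to $X$ is zero, because $H^1(X,\CC)^G=0$. So the cokernel of $\Alb(X)\to\Alb(Y)$ is nonzero. The natural map from $Y$ to this cokernel is nonconstant and contracts $F$ to a point. The pullback $D$ of an ample class is nonzero and nef, and $D\cdot F\cdot H^2=0$. Since $F^2\cdot H^2=0$, the Hodge Index Theorem shows that $D$ is proportional to $F$. Hence $D^2\cdot H^2=0$ and the image is a curve.

In either case let $p$ be the Stein factorization. Its fibers are numerically proportional to $F$ and to $M$. The curves it contracts are those of degree zero against $M$, and $\Lambda$ permutes these, so $p$ is equivariant. The components of $F$ and $M$ lie in fibers. If some other component $D'$ of a fiber met $F$ or $M$, then $F\cdot D'\cdot H^2$ or $M\cdot D'\cdot H^2$ would be positive. This is impossible for a class proportional to a fiber. As the fibers are connected, the last assertion follows.
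\end{pf}

So far $C$ could be rational, with $\Gamma$ of finite index in $\Lambda$. The character of Lemma~\ref{lm:sign} excludes this.

\begin{proposition}\label{pr:genus}
The subgroup $\Lambda'$ can be chosen so that $C$ has genus at least two.
\end{proposition}

\begin{pf}
Start with any $\Lambda'$. Let $C_0=\Lambda\backslash C$, and let $q\colon\BB\to C_0$ be the resulting $\Lambda$-invariant map. We find three points of $C_0$ over which every component of the fiber of $q$ is multiple.

Let $u_1$ be the image of a mirror. Every component of $q^{-1}(u_1)$ is a mirror $\BB_x$. Since $q$ is invariant under $r_x$, its multiplicity along $\BB_x$ is divisible by ten.

Let $u_2$ be the image of $\widetilde F$. Every component of $q^{-1}(u_2)$ is a translate of $\widetilde F$. By Proposition~\ref{pr:hypersurface}(c) and the invariance of $q$, its multiplicity is divisible by five.

Let $\Lambda^+=\ker\epsilon$, which has index two. By Proposition~\ref{pr:stabilizer} the stabilizer of the point $p(F)\in C$ is $\Lambda'\Gamma$, which lies in $\Lambda^+$. In particular the kernel of the action of $\Lambda$ on $C$ lies in $\Lambda^+$. So $\Lambda^+\backslash C\to C_0$ is a double cover, and it is unramified over $u_2$. It is ramified over $u_1$, since $r_x\notin\Lambda^+$ fixes the image of $\BB_x$ in $C$. A double cover of compact curves has an even number of branch points, so there is a branch point $u_3$ different from $u_1$ and $u_2$. The map $q$ factors through the double cover, so all its multiplicities over $u_3$ are even.

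Give $C_0$ the orbifold structure with cone points of orders $10,5,2$ at $u_1,u_2,u_3$. Since $\frac1{10}+\frac15+\frac12<1$, this orbifold is the quotient of the disc $\DD$ by a cocompact Fuchsian group $\Theta_0$. The divisibility of the multiplicities says that $q$ lifts locally to $\DD$. As $\BB$ is simply connected, it lifts globally, and the lift is equivariant for a homomorphism $\Lambda\to\Theta_0$.

Intersect $\Lambda'$ with the preimage of a torsion-free normal subgroup of finite index in $\Theta_0$. The new $Y$ has a nonconstant map to a curve of genus at least two which is finite over $C_0$. This map contracts the curves of degree zero against $M$, so it factors through the new $C$.
\end{pf}

Fix such a $\Lambda'$. Make $C$ an orbifold by attaching to each point the greatest common divisor of the multiplicities of the fiber of $p$ over it. Let $N'\subset\Lambda'$ be the image of the fundamental group of a smooth fiber. For any fibration of a compact K\"ahler manifold over a curve, the quotient by this image is the orbifold fundamental group of the base (see \cite[Section 4]{Catanese}). So we have an exact sequence
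\begin{equation}\label{eq:exact}
1\to N'\to\Lambda'\to\pi_1^{\mathrm{orb}}(C)\to1.
\end{equation}
The orbifold $C$ has universal cover $\DD$, and $p$ lifts to $P\colon\BB\to\DD$. Since $\Lambda$ acts on this orbifold, $P$ is equivariant for a homomorphism $\theta\colon\Lambda\to\Aut(\DD)$ extending the one in (\ref{eq:exact}). The group $\Lambda'/N'$ acts properly and cocompactly on both $N'\backslash\BB$ and $\DD$, so the induced map
$$\bar P\colon N'\backslash\BB\to\DD$$
is proper.

\begin{theorem}\label{th:image}
The commutator subgroup $[\Gamma,\Gamma]$ has index five in $\Gamma$. It is a normal subgroup of $\Lambda$, and $\Lambda/[\Gamma,\Gamma]$ is a cocompact Fuchsian group. In particular $\Gamma$ has infinite index in $\Lambda$.
\end{theorem}

\begin{pf}
The group $\theta(\Lambda)$ contains $\pi_1^{\mathrm{orb}}(C)$ with finite index, so it is a cocompact Fuchsian group. We show that $N=\ker\theta$ is $[\Gamma,\Gamma]$.

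The general fiber of $\bar P$ is a smooth fiber of $p$. It is connected, and its fundamental group maps onto $N'$. The same then holds for every fiber, since $\bar P$ is proper and each fiber is a deformation retract of a neighborhood containing smooth fibers. So all fibers of $P$ are connected.

In particular $\widetilde F$ is a whole fiber of $P$. Thus $N$ preserves it, and $N\subset\Gamma$ by Proposition~\ref{pr:stabilizer}. The group $\theta(\Gamma)=\Gamma/N$ fixes the point $P(\widetilde F)$, so it is cyclic.

Since $F$ is irreducible, its multiplicity in $p$ is the order of the cone point below it. So $P$ has multiplicity one along $\widetilde F$. By Proposition~\ref{pr:hypersurface}(c), $\theta$ sends a nonseparating twist to a rotation of order five. The abelianization of $\Gamma$ has order at most five, so it is $\Gamma/N$, and $N=[\Gamma,\Gamma]$.
\end{pf}

\begin{remark}
The proof identifies the image exactly: an element $g\in\Lambda$ comes from a mapping class if and only if $\theta(g)$ fixes $P(o)$. Since $\Gamma$ contains an infinite normal subgroup of a lattice, it is Zariski dense and its limit set is the whole sphere at infinity. So it is a thin group, and it is not geometrically finite.
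\end{remark}

\section{The Kernel}

\begin{theorem}\label{th:kernel}
The group $\Gamma$ has a subgroup of finite index whose second rational homology is infinite-dimensional. Hence $\Gamma$ is not finitely presented, and $\ker\rho$ is not the normal closure of any finite subset of $\Mod$. In particular it is not generated by the fifth powers of Dehn twists together with the hyperelliptic involution.
\end{theorem}

\begin{pf}
The group $N'=\Lambda'\cap[\Gamma,\Gamma]$ has finite index in $\Gamma$. It acts freely on $\BB$, so its homology is that of the manifold $N'\backslash\BB$.

Let $D$ be a component of $M$ and let $Z\subset D$ be a complete curve. The point $p(D)$ has infinitely many preimages $z_1,z_2,\dots$ in $\DD$. Over each $z_j$ choose a component $D_j$ of the preimage of $D$ in $N'\backslash\BB$. Since $\bar P$ is proper, $D_j$ is a finite unramified cover of $D$. Let $Z_j\subset D_j$ be the preimage of $Z$, a compact curve.

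Intersection with $D_i$ is a linear functional on $H_2(N'\backslash\BB,\QQ)$. For $i\neq j$ we have $D_i\cdot Z_j=0$, because the two lie in different fibers. By (\ref{eq:restrict}) we have $D_j\cdot Z_j=-H\cdot Z_j<0$. So the classes of the $Z_j$ are linearly independent.

Thus $N'$ is not finitely presented, and neither is $\Gamma$. Since $\Mod$ is finitely presented, $\ker\rho$ is not the normal closure of a finite set. The last assertion follows because there are only two conjugacy classes of Dehn twists.
\end{pf}

Powers of twists are relations supported on proper subsurfaces. Even all relations of this kind together do not suffice.

\begin{corollary}
The kernel of $\rho$ is not generated by its periodic and reducible elements.
\end{corollary}

\begin{pf}
We show that these elements generate the normal closure of a finite set. There are finitely many conjugacy classes of periodic elements, and finitely many orbits of multicurves $\gamma$. Each group $\Stab(\gamma)$ is finitely generated. If $\rho(\Stab(\gamma))$ is finitely presented, then $\ker\rho\cap\Stab(\gamma)$ is the normal closure in $\Stab(\gamma)$ of a finite set. So it suffices to check that these images are finitely presented.

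If $\gamma$ contains a separating curve, it contains only one, and the image is finite by Lemma~\ref{lm:twists}(c). If $\gamma$ has three components, the multitwists have finite index in $\Stab(\gamma)$, and again the image is finite.

Otherwise $\gamma$ consists of $r=1$ or $2$ nonseparating curves. By Lemma~\ref{lm:twists} their twists fix a ball $\BB_\gamma$ of dimension $3-r$, on which $\rho(\Stab(\gamma))$ acts properly. The normalization $X_\gamma$ of the corresponding closed stratum of $X$ also has dimension $3-r$. Its fundamental group maps to a subgroup $\Gamma_\gamma$ of $\rho(\Stab(\gamma))$, and by equivariance $f$ lifts to a map $X_\gamma\to\Gamma_\gamma\backslash\BB_\gamma$. This map is generically finite by Proposition~\ref{pr:period}. Its source is compact, so it is onto. Hence $\rho(\Stab(\gamma))$ acts cocompactly on $\BB_\gamma$, and so is finitely presented.
\end{pf}

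\begin{remark}
Theorem~\ref{th:kernel} carries over to the $\SU(2)$ theory at Chern--Simons level three. By \cite[Theorem 1.5]{BHMV} its genus two representation is the tensor product of $\rho$ with a representation of finite image. Its projective image therefore maps onto $\Gamma$ with finite kernel, and is not finitely presented either.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AMU} J. E. Andersen, G. Masbaum and K. Ueno, \emph{Topological quantum field theory and the Nielsen--Thurston classification of $M(0,4)$}, Math. Proc. Cambridge Philos. Soc. \textbf{141} (2006).

\bibitem{AF} J. Aramayona and L. Funar, \emph{Quotients of the mapping class group by power subgroups}, Bull. London Math. Soc. \textbf{51} (2019).

\bibitem{AC} E. Arbarello and M. Cornalba, \emph{Calculating cohomology groups of moduli spaces of curves via algebraic geometry}, Publ. Math. IH\'ES \textbf{88} (1998).

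\bibitem{ACG} E. Arbarello, M. Cornalba and P. Griffiths, \emph{Geometry of Algebraic Curves, Volume II}, Springer, 2011.

\bibitem{BHMV} C. Blanchet, N. Habegger, G. Masbaum and P. Vogel, \emph{Topological quantum field theories derived from the Kauffman bracket}, Topology \textbf{34} (1995).

\bibitem{Catanese} F. Catanese, \emph{Fibred K\"ahler and quasi-projective groups}, Adv. Geom., special issue (2003).

\bibitem{Cornalba} M. Cornalba, \emph{The Picard group of the moduli stack of stable hyperelliptic curves}, Rend. Lincei Mat. Appl. \textbf{18} (2007).

\bibitem{CH} M. Cornalba and J. Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ecole Norm. Sup. \textbf{21} (1988).

\bibitem{Deraux} M. Deraux, \emph{Forgetful maps between Deligne--Mostow ball quotients}, Geom. Dedicata \textbf{150} (2011).

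\bibitem{DM} B. Deroin and J. March\'e, \emph{Toledo invariants of topological quantum field theories}, arXiv:2207.09952.

\bibitem{ES} J. Eells and J. H. Sampson, \emph{Harmonic mappings of Riemannian manifolds}, Amer. J. Math. \textbf{86} (1964).

\bibitem{EF} P. Eyssidieux and L. Funar, \emph{Orbifold K\"ahler groups related to mapping class groups}, arXiv:2112.06726.

\bibitem{FLW} M. Freedman, M. Larsen and Z. Wang, \emph{The two-eigenvalue problem and density of Jones representation of braid groups}, Comm. Math. Phys. \textbf{228} (2002).

\bibitem{Funar99} L. Funar, \emph{On the TQFT representations of the mapping class groups}, Pacific J. Math. \textbf{188} (1999).

\bibitem{Funar20} L. Funar, \emph{On mapping class group quotients by powers of Dehn twists and their representations}, arXiv:2009.05961.

\bibitem{FK} L. Funar and T. Kohno, \emph{On Burau representations at roots of unity}, arXiv:0907.0568.

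\bibitem{FP} L. Funar and W. Pitsch, \emph{Images of quantum representations of mapping class groups and Dupont--Guichardet--Wigner quasi-homomorphisms}, arXiv:1209.0302.

\bibitem{GM} P. Gilmer and G. Masbaum, \emph{Integral lattices in TQFT}, Ann. Sci. \'Ecole Norm. Sup. \textbf{40} (2007).

\bibitem{GMW} P. Gilmer, G. Masbaum and P. van Wamelen, \emph{Integral bases for TQFT modules and unimodular representations of mapping class groups}, Comment. Math. Helv. \textbf{79} (2004).

\bibitem{HM} J. Harris and D. Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. \textbf{67} (1982).

\bibitem{Hartman} P. Hartman, \emph{On homotopic harmonic maps}, Canad. J. Math. \textbf{19} (1967).

\bibitem{Jones} V. F. R. Jones, \emph{Hecke algebra representations of braid groups and link polynomials}, Ann. of Math. \textbf{126} (1987).

\bibitem{Kapovich} M. Kapovich, \emph{On normal subgroups in the fundamental groups of complex surfaces}, arXiv:math/9808085.

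\bibitem{LW} M. Larsen and Z. Wang, \emph{Density of the $\mathrm{SO}(3)$ TQFT representation of mapping class groups}, Comm. Math. Phys. \textbf{260} (2005).

\bibitem{Livne} R. Livn\'e, \emph{On certain covers of the universal elliptic curve}, Ph.D. thesis, Harvard University, 1981.

\bibitem{RT} N. Reshetikhin and V. Turaev, \emph{Invariants of $3$-manifolds via link polynomials and quantum groups}, Invent. Math. \textbf{103} (1991).

\bibitem{ST} G. C. Shephard and J. A. Todd, \emph{Finite unitary reflection groups}, Canad. J. Math. \textbf{6} (1954).

\bibitem{Siu} Y.-T. Siu, \emph{The complex-analyticity of harmonic maps and the strong rigidity of compact K\"ahler manifolds}, Ann. of Math. \textbf{112} (1980).

\bibitem{Totaro} B. Totaro, \emph{The topology of smooth divisors and the arithmetic of abelian varieties}, Michigan Math. J. \textbf{48} (2000).

\bibitem{Weil} A. Weil, \emph{Adeles and Algebraic Groups}, Birkh\"auser, 1982.

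\bibitem{Wenzl} H. Wenzl, \emph{Hecke algebras of type $A_n$ and subfactors}, Invent. Math. \textbf{92} (1988).

\end{thebibliography}

\end{document}
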